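\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\Cox{\hfill$\Box$\medskip}
\def\E{{\bf E}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\FF{{\mathbb F}}
\def\A{{\cal A}}
\def\C{{\cal C}}
\def\ee{\epsilon}
\def\loss{{\rm loss}}
\def\leak{{\rm leak}}

\begin{document}
\begin{center}
{\large\bf LIOUVILLE COVERS DETERMINE THE GREEN FUNCTION\\
AND THE CONFORMAL STRUCTURE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Martin capacity shows that two random walks on a group whose Green
functions are comparable have the Liouville property on the same
quotients. We prove the converse for symmetric, finitely supported walks on
free groups. We also prove that a point of Teichm\"uller space is
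determined by the list of regular covers on which all bounded harmonic
functions are constant. Both results follow from a general theorem that
recovers covariance forms of a walk from its Liouville quotients.
\end{abstract}

\section{Introduction}

Lyons and Sullivan (1984) showed that the deck group of a regular cover of a
closed manifold often decides whether the cover is {\em Liouville}, that is,
whether all its bounded harmonic functions are constant. Nilpotent covers
are Liouville for every metric on the base, and nonamenable covers for none.
We ask how much of the metric can be read from the remaining covers. Our
main result, Theorem~\ref{main}, concerns random walks on groups. We begin
with its consequence for surfaces, where harmonic functions depend only on
the conformal structure, and where all of this structure can be recovered.

\begin{thm}\label{surf}
Let $f:X\to X'$ be a homeomorphism of closed orientable hyperbolic surfaces.
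Suppose that $f$ carries every Liouville regular cover of $X$ to a Liouville
cover of $X'$. Then $f$ is homotopic to an isometry.
\end{thm}

For random walks, the corresponding invariant comes from Benjamini, Pemantle
and Peres (1995). They call two random sets {\em intersection-equivalent} if
their probabilities of meeting an arbitrary set agree up to a constant
factor. Their capacity estimate transfers the Liouville property between
walks with comparable Green functions. On a free group, no other pair of
walks allows such a transfer for all quotients.

\begin{thm}\label{free}
Let $\mu$ and $\nu$ be symmetric probability measures with finite generating
supports on a free group $F$ of rank at least $2$. The following are
equivalent.
\begin{enumerate}
\item[(i)] Every quotient of $F$ that is Liouville for $\mu$ is Liouville
for $\nu$.
\item[(ii)] The ratio of the Green functions $G_\mu/G_\nu$ on $F$ is bounded
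away from $0$ and $\infty$.
\item[(iii)] The ranges of the two walks on $F$ are intersection-equivalent.
\end{enumerate}
\end{thm}

\noindent{\bf Remarks:}\\
1.\ Both theorems assume only an inclusion between two families of Liouville
covers, and conclude that the families coincide.\\
2.\ The {\em stability problem} asks whether (i) holds for all pairs
$\mu,\nu$; see Gournay (2026) and Forghani and Frisch (2026) for recent
accounts. Theorem~\ref{free} determines exactly the pairs for which it
holds. For graphs and manifolds without a cocompact group of symmetries,
T.~Lyons (1987) and Benjamini (1991) showed that the Liouville property is
not a quasi-isometry invariant. Peres and Zheng (2020) and Erschler and
Frisch (2022) proved stability for certain classes of groups.

\medskip
Section~2 states and proves the main result. Section~3 gives examples and
the easy implications in Theorem~\ref{free}. Section~4 completes the proof of
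that theorem, and Section~5 proves Theorem~\ref{surf}. Section~6 records the
sources of the method and some remaining questions.

\section{Main result}

A {\em step distribution} on a finitely generated group $\Gamma$ is a
symmetric probability measure $\mu$ with generating support, under which word
length has finite moments of all orders. Steps multiply on the left, so $h$
is harmonic if $h(x)=\sum_g\mu(g)h(gx)$. A quotient of $\Gamma$ is
{\em $\mu$-Liouville} if it is Liouville for the image of $\mu$. For a
subgroup $\Gamma_0$ of finite index, let $\mu_{\Gamma_0}$ be the law of the
walk at its first return to $\Gamma_0$. This is a step distribution on
$\Gamma_0$.

We use two classical facts. Restriction is a bijection from bounded
$\mu$-harmonic functions to bounded $\mu_{\Gamma_0}$-harmonic functions
(Furstenberg 1971). A walk with a step distribution is Liouville if and only
if the entropy of its position at time $n$ is $o(n)$ (Derriennic 1980;
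Kaimanovich and Vershik 1983).

\begin{defn}
The {\em covariance form} of $\mu$ on $\Gamma_0$ assigns to each homomorphism
$\chi:\Gamma_0\to\R$ the number
$\sigma_\mu(\chi)=\sum_g\mu_{\Gamma_0}(g)\chi(g)^2$.
\end{defn}

By Wald's identity, restricting $\chi$ to a subgroup of index $j$ in
$\Gamma_0$ multiplies $\sigma_\mu(\chi)$ by $j$.

\begin{thm}\label{main}
Let $\mu,\nu$ be step distributions on $\Gamma$. Suppose that a subgroup
$\Gamma_0$ of finite index maps onto a free group, and that $\sigma_\mu$ and
$\sigma_\nu$ are not proportional on the homomorphisms $\Gamma_0\to\R$ that
factor through this free group. Then $\Gamma$ has a quotient that is
$\mu$-Liouville and not $\nu$-Liouville.
\end{thm}

The quotient comes from an affine action on a vector space over $\FF_2$. The
walk feeds random bits into an infinite sequence of finite linear channels.
Under $\nu$ the later channels transmit almost all of their input, and under
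$\mu$ almost none. The channels run more and more slowly, so that their own
operation produces no entropy in the limit. We first explain the slowing
down, then build one channel, and then connect the channels.

\subsection*{Slowing down a walk}

Let $F$ be the free group on a finite alphabet $\A$. Words in $\A^{\pm1}$
need not be reduced, and act from right to left. A {\em word measure} is a
finite measure $\lambda$ on nonempty words that is invariant under formal
inversion, has finite length moments of all orders, and whose support
generates $F$. It is a {\em letter measure} if it is carried by single
letters. Convergence of word measures refers to the norm
$\sum_w|\lambda(w)|\,|w|^2$. Write $\chi_s$ for the exponent sum of
$s\in\A$, and put
$$|\lambda|=\sum_w\lambda(w)|w|,\qquad
\sigma_s(\lambda)=\sum_w\lambda(w)\chi_s(w)^2 .$$
Words, also called steps, arrive in a Poisson process with intensity
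$\lambda$. Let $w_t$ be the concatenation of those arriving by time $t$.

On a finite transitive $F$-set $Q$ with base point $o$, the steps drive a
chain that is reversible for counting measure. An {\em excursion} starts
with a step from $o$ and lasts until a step ends at $o$. Rates of excursions
are measured per unit of time spent at $o$. Let $\omega$ be an antisymmetric
function on the edges of the Schreier graph, and let $\omega(w,q)$ be its sum
along the path traced by $w$ from $q$. The integral, against the excursion
rates, of the squared sum of $\omega$ along an excursion equals
\begin{equation}\label{dir}
\min_{\phi:Q\to\R}\ \sum_{q,w}\lambda(w)
\bigl(\omega(w,q)+\phi(wq)-\phi(q)\bigr)^2 .
\end{equation}
Indeed, for the minimizer the corrected sums form a martingale, and the chain
spends the same proportion of time at each point.

Now let $Q$ be a {\em bouquet}: for each $s\in\A$ there is a cycle of length
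$\ell(s)\ge3$, and these cycles meet only at $o$. The letter $s$ rotates its
own cycle and fixes all other points. Follow an excursion letter by letter,
and record $s$ or $s^{-1}$ each time it traverses the whole $s$-cycle between
two passages through $o$. Let $\lambda^Q(w)$ be the rate of excursions with
the nonempty record $w$. This measure is symmetric by reversibility, and has
all moments because the chain is finite.

\begin{lem}\label{slow}
Fix a word measure $\lambda$ and positive integers $l(s)$, and let
$\ell(s)=n\,l(s)$. As $n\to\infty$, the measures $n\lambda^Q$ converge to the
letter measure $r(s^{\pm1})=\sigma_s(\lambda)/(2l(s))$.
\end{lem}

\noindent{\sc Proof:} We first show that
$n\sigma_s(\lambda^Q)\to\sigma_s(\lambda)/l(s)$. Apply (\ref{dir}) with
$\omega=1/\ell(s)$ on the positively oriented edges of the $s$-cycle and
$\omega=0$ off this cycle. If $q$ is farther than $|w|$ from $o$, then
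$\omega(w,q)$ is $\chi_s(w)/\ell(s)$ or $0$, according as $q$ is on the
$s$-cycle or not. The other points contribute $O(|w|^3/n^2)$ to
$\sum_q\omega(w,q)^2$. Thus $\phi=0$ gives
$\sigma_s(\lambda^Q)\le\sigma_s(\lambda)/\ell(s)+O(n^{-2})$.

For the lower bound, let $\phi$ be the minimizer. Since the support of
$\lambda$ generates $F$, the sum in (\ref{dir}) dominates a fixed multiple of
the corresponding sum over single letters. Hence $\phi$ changes by
$O(n^{-1/2})$ along each edge. Keep only the words of length at most $j$,
expand the square, and discard $(\phi(wq)-\phi(q))^2$. The cross term is
$$-4\sum_q\phi(q)\sum_{|w|\le j}\lambda(w)\omega(w,q).$$
The inner sums are $O(1/n)$, add up to zero, and vanish by symmetry when $q$
is farther than $j$ from $o$. So the cross term is $O(n^{-3/2})$. Let
$n\to\infty$ and then $j\to\infty$.

It remains to show that $\sum_{|w|\ge2}\lambda^Q(w)|w|^2=o(1/n)$. Excursions
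containing a step longer than $\sqrt n$ have rate at most
$|Q|\,\lambda\{|w|>\sqrt n\}$, which decays faster than any power of $n$.
Mean hitting times in $Q$ are $O(n^2)$, so the fourth moment of the total
length of an excursion is polynomially bounded. By Cauchy--Schwarz these
excursions are negligible.

Let $A$ be the set of points at distance at least $n/3$ from $o$. A piecewise
linear test function shows that the effective conductance between $o$ and $A$
is $O(1/n)$. The resistance from $o$ to a point $q$ within distance $\sqrt n$
is $O(\sqrt n)$. The squared probability of hitting $A$ before $o$ from $q$ is
at most the product of these two quantities. In an excursion without long
steps, each traversal requires a step ending in $A$, and the step that
completes it ends within distance $\sqrt n$ of $o$. By the strong Markov
property, such excursions with at least $j$ traversals have rate at most
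$Cn^{-1}(Cn^{-1/4})^{j-1}$. This finishes the proof. \Cox

\subsection*{A channel that distinguishes two walks}

From now on $\A=\{\alpha,\beta,\kappa,\gamma,c_1,c_2,c_3,b\}$. A
{\em $b$-letter} is an occurrence of $b$ or $b^{-1}$, and likewise for the
other letters. Let $B(\lambda)$ be the rate at which $b$-letters arrive. Call
$\lambda$ {\em $\ee$-good} if $\lambda(\kappa)>0$, if
$B(\lambda)<\ee\lambda(c_i)$ for $i=1,2,3$, and if the proportion of
$b$-letters that arrive in words of length at least two is less than $\ee$.

\begin{defn}
A {\em channel} $\C$ of width $m$ consists of a finite-dimensional
$\FF_2$-space $V$, a representation $\pi:F\to GL(V)$ with $\pi(b)=I$, a linear
map $O:V\to\FF_2^m$, and subspaces $U\subseteq S\subseteq\ker O$ with
$\dim U=m$.
\end{defn}

For $g\in GL(V)$ put $\|g\|=\dim(S+gS)-\dim S$. Then $\|g^{-1}\|=\|g\|$ and
$\|gg'\|\le\|g\|+\|g'\|$. Let $v_1,v_2,\ldots$ be the subwords between
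consecutive $b$-letters in the stream generated by $\lambda$, and define
$$\leak(\C,\lambda)=\lim_{n}\frac1n\sum_{j\le n}\frac{\|\pi(v_j)\|}{m},\qquad
\loss(\C,\lambda)=1-\lim_{n}\frac1n\sum_{j\le n}
\frac{{\rm rank}\,(O\pi(v_j)|_U)}{m}.$$
These limits exist and are constant, by the ergodic theorem. They are
unchanged if $\lambda$ is multiplied by a constant or $\C$ is replaced by a
direct sum of copies of itself. They are continuous in $\lambda$ at every
letter measure, because the summands are bounded and the long-run
distribution of $v_j$ converges.

\begin{pr}\label{chan}
Let $\theta:\A\to(0,\infty)$ satisfy $\theta(\alpha)\ne\theta(\beta)$, and let
$\ee>0$. There are a channel $\C$ and a letter measure $r$ such that
$\leak(\C,r)<\ee$, $\loss(\C,\theta r)<\ee$, and $\theta r$ is $\ee$-good.
Here $(\theta r)(s^{\pm1})=\theta(s)r(s)$.
\end{pr}

\noindent{\sc Proof:} Take $r=1$ on $\alpha,\beta,\kappa,\gamma$ and
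$r(b)=1/(2T)$. Thus the word $v$ between two $b$-letters is collected during
an exponential time of mean $T$ under $r$, and of mean $T/\theta(b)$ under
$\theta r$. We shall choose, in this order, a length $L$, the time $T$, a
finite group, a finite field, and the rates $r(c_i)$. The constants $C,c,p$
depend only on $\theta$.

{\em A set that only one walk visits.} Let $Z_t$ be the walk on the free group
$\Phi=\langle\alpha,\beta\rangle$ driven by these two letters. Under
$\theta r$ it has a speed $a>0$ and converges to an infinite reduced word.
Let $p_s$ be the probability that this word starts with $s$, and let $\zeta$
be the effective conductance to infinity. The series and parallel laws give
$$\frac1{\zeta p_s}=\frac1{\theta(s)}+\frac1{\zeta(1-p_s)},\qquad
p_\alpha+p_\beta=\frac12 ,$$
so $p_\alpha\ne p_\beta$. The limit word is a Markov chain that moves from $s$
to $s'\ne s^{-1}$ with probability $p_{s'}/(1-p_s)$ (Dynkin and Malyutov
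1961). Its stationary weights are proportional to $p_s(1-p_s)$. Hence the
proportion of $\alpha$-letters in the reduced form of $Z_t$ tends to some
$f\ne1/2$.

Let $Y=Y^{-1}$ be the set of reduced words with length in $[aL/2,2aL]$ whose
proportion of $\alpha$-letters differs from $1/2$ by at least $|f-1/2|/2$.
Under $\theta r$, the probability that $Z_t\in Y$ throughout $[L-1,L]$ tends
to one as $L\to\infty$. Under $r$ the Green function is a constant times
$3^{-|g|}$, and $Y$ contains an exponentially small fraction of each sphere.
So under $r$ the expected total time in $Y$ is at most $Ce^{-cL}$.

{\em Tokens.} Put one token at each point of $\Phi$. The letters $\alpha$ and
$\beta$ move all tokens by left multiplication, and other letters do not move
them. Each $\kappa$-letter {\em kicks} the token at the identity $e$. Let
$N_x$ be the number of kicks that $v$ gives to the token starting at $x$, and
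put $W=\sum_xN_x^2$. Let $H$ count the triples consisting of a
$\gamma$-letter of $v$, a token lying in $Y$ at that moment, and a later kick
in $v$ of this token. Transience and the last paragraph give
\begin{equation}\label{WH}
\E W\le CT\ \mbox{ under $r$ and $\theta r$},\qquad
\E H\le CTe^{-cL}\ \mbox{ under $r$}.
\end{equation}

Divide time into intervals of length $2L$. For each interval consider the
token that is at $e$ at its midpoint. Call the interval {\em useful} if
\begin{itemize}
\item this token lies in $Y$ throughout the first and last units of time,
\item each of these two units contains a $\gamma$-letter, and
\item the token receives exactly one kick in the interval, from $\kappa$
rather than $\kappa^{-1}$.
\end{itemize}
Under $\theta r$, and for large $L$, intervals are useful independently with
probability at least $p>0$. Indeed, the paths of the token forward and
backward from the midpoint are independent copies of $Z$. With probability
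bounded below, the first condition holds and the time spent at $e$ lies in
$[1,C]$. Given such paths, the other two conditions have probability bounded
below.

Put $D=\lfloor\eta T/L\rfloor$. We can fix $\eta=\eta(\ee,\theta)>0$ so that,
for large $T/L$, the word $v$ contains at least $D$ useful intervals with
probability greater than $1-\ee/2$ under $\theta r$. Once $L$ and $T$ are
fixed, replace $\Phi$ by a finite quotient $\bar\Phi$ into which a very large
ball injects. By dominated convergence, this last statement and (\ref{WH})
remain true, with $C$ doubled.

{\em The channel.} A {\em particle} is a triple $(y,\xi,h)$, where
$$y\in Y\cup\{*\},\qquad \xi\in\{-1,1\}^{\bar\Phi\cup\{*\}},\qquad
h\in\Z/2D\Z .$$
We call $y$ its lane and $h$ its height. Let $V$ have the particles as a
basis over a finite field $\FF$ of characteristic two. The letters act as
follows.
\begin{itemize}
\item $\alpha$ and $\beta$ permute the coordinates of $\xi$ as they permute
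the tokens, fixing $*$.
\item $\kappa$ adds $\xi(e)$ to $h$.
\item $\gamma$ exchanges $\xi(y)$ and $\xi(*)$, where $y$ is the lane. In lane
$*$ it does nothing.
\item $c_1,c_2,c_3$ act on the lane index alone, by three generators of
$GL_{|Y|+1}(\FF)$: a diagonal matrix, a transvection and a cyclic permutation.
\end{itemize}
Let $S$ be spanned by the particles with $0\le h<D$, and $U$ by those among
them in lane $*$. Let $O$ read the coordinates in lane $*$ with $D\le h<2D$.
Regarded over $\FF_2$, this is a channel. Ratios of dimensions are the same
over $\FF$ and over $\FF_2$.

{\em The leak.} Suppose that $g$ permutes the particles and adds
$\Delta(y,\xi)$ to the height. Counting the particles that leave $S$ gives
\begin{equation}\label{count}
\frac{\|g\|}{m}\le\frac1D\sum_y\mathop{\rm average}_{\xi}|\Delta(y,\xi)| .
\end{equation}
Let $P$ be the product of the $\alpha$-, $\beta$- and $\kappa$-letters in $v$.
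It adds $\sum_xn_x\xi(x)$ to the height, where $n_x$ is the signed number of
kicks and $|n_x|\le N_x$. Hence $\|P\|/m\le(|Y|+1)\sqrt W/D$.

Now $\pi(v)$ is the product of $P$ and one conjugate $P'\pi(s)P'^{-1}$ for
each remaining letter $s$, where $P'$ is the part of $P$ applied after $s$. A
$c_i$-letter commutes with $P'$ and preserves $S$, so it contributes zero.
The conjugate of a $\gamma$-letter changes the height in lane $y$ by at most
twice the number of later kicks of the token then at $y$. By (\ref{count})
these conjugates contribute at most $2H/D$ in all. Whatever the field and the
rates $r(c_i)$, we obtain
\begin{equation}\label{leak}
\leak(\C,r)\le\frac{C(|Y|+1)\sqrt T+CTe^{-cL}}{D}.
\end{equation}
This is less than $\ee$ if $L$ is large and then $T$ is large.

{\em The loss.} Condition on the letters of $v$ other than the $c_i$ and on
their times, and suppose that there are $D$ useful intervals. Before, between
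and after these letters, the $c_i$ supply matrices acting on the lanes. For
the moment, choose these to be permutation matrices, as follows. In each of
the first $D$ useful intervals select one $\gamma$-letter in the first unit of
time and one in the last. Route lane $*$ so that at each selected letter it
occupies the lane labelled by the position of the token of that interval. At
all other $\gamma$-letters, and at the end, it occupies lane $*$.

Along this route, the token borrows the sign $\xi(*)$, is kicked once, and
returns the sign. The total change of height is therefore
$$D\xi(*)+\sum_xn'_x\xi(x),\qquad\mbox{where }|n'_x|\le N_x .$$
Since $D=-D$ modulo $2D$, it follows that
\begin{equation}\label{rank}
{\rm rank}\,(O\pi(v)|_U)\ge m\,(1-\sqrt W/D)
\end{equation}
for this choice of matrices.

Each minor of $O\pi(v)|_U$ is a polynomial in the entries of the lane
matrices, with coefficients in $\FF_2$ that do not depend on $\FF$. So
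(\ref{rank}) also holds for independent uniform invertible matrices, with
probability tending to one as $|\FF|\to\infty$. For fixed $\FF$, the actual
lane matrices converge in law to independent uniform ones as all
$r(c_i)\to\infty$. Taking these limits in turn gives
$\loss(\C,\theta r)\le\ee/2+C\sqrt T/D+o(1)$, which is less than $\ee$ if $T$
was large. Large rates $r(c_i)$ also make $\theta r$ $\ee$-good. \Cox

\subsection*{Connecting channels}

A {\em module} will mean a linear representation $M$ of $F$ over $\FF_2$,
together with an input subspace $U$ of finite dimension $m$ that $b$ fixes
pointwise. Start at $0\in M$, apply a word $w$, and add an arbitrary vector of
$U$ at each $b$-letter. The possible results form a subspace $R(w)$. Its
dimension is subadditive under concatenation, and does not decrease when $w$
is extended at either end. By Kingman's theorem, almost surely
\begin{equation}\label{rho}
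\rho(M,\lambda):=\lim_{t\to\infty}\frac{\dim R(w_t)}t
=\inf_{t>0}\frac{\E\dim R(w_t)}t .
\end{equation}
The kernel of the map from input sequences to $R(w_t)$ thus grows in dimension
at rate $\delta(M,\lambda):=mB(\lambda)-\rho(M,\lambda)$.

To bound entropy we need a third quantity. Let $e_d(M,\lambda)$ be the infimum
of the numbers $a$ with the following property: there are nonrandom increasing
sets $E_t\subseteq GL(M)\times M^d$ of size $O(2^{at})$ such that almost surely
$\{w_t\}\times R(w_t)^d\subseteq E_t$ for all large $t$. There are $16$
letters, so listing the possible words gives
\begin{equation}\label{list}
e_d(M,\lambda)\le4|\lambda|+d\,\rho(M,\lambda).
\end{equation}

Take a channel $\C$ of width $m$, a bouquet $Q$, and a module $M'$ whose input
space $U'$ has dimension $mK^3$. Identify $U'$ with the space of {\em tapes},
that is, functions $(\Z/K\Z)^3\to\FF_2^m$. Put
\begin{equation}\label{rec}
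M=V\oplus\bigoplus_{q\in Q}(U'\oplus M') ,
\end{equation}
with input space $U\subseteq V$. Each summand $U'\oplus M'$ is a {\em cell}
holding a tape $\tau$ and a vector $z$. A letter $s\in\A$ acts by three rules.
\begin{itemize}
\item It acts on $V$ by $\pi(s)$.
\item It moves the cell at $q$ to $sq$. The contents of the cell leaving $o$
become $(\tau,sz)$ if $s\ne b$, and $(\tau,bz+\tau)$ if $s=b$.
\item If $s=c_i$, the tape of the cell at $\kappa o$ is shifted by the $i$th
unit vector. If $s=b$, the image under $O$ of the $V$-component is added to
site $0$ of this tape. We call this a {\em write}.
\end{itemize}
The letters $c_i$ and $b$ fix $\kappa o$, so the rules do not conflict. Each
rule is invertible, and $b$ fixes $S$ pointwise. Thus $M$ is a module.

\begin{lem}\label{step}
Suppose that $\lambda$ and $\lambda'=\lambda^Q$ are word measures. Then
\begin{enumerate}
\item[(a)] $\rho(M,\lambda)\le\rho(M',\lambda')$ and
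$\rho(M,\lambda)\le mB(\lambda)\,\leak(\C,\lambda)$;
\item[(b)] $e_d(M,\lambda)\le e_{d+d_0}(M',\lambda')$, where
$d_0=\dim V+|Q|\dim U'$;
\item[(c)] if $\lambda$ is $\ee$-good with $\ee<1/2$, then for an absolute
constant $C$,
$$\delta(M,\lambda)\le\delta(M',\lambda')+mB(\lambda)\Bigl[\loss(\C,\lambda)
+C\ee+C\,\frac{\ell(b)+\lambda(b)/\lambda(\kappa)}{K^3}\Bigr].$$
\end{enumerate}
\end{lem}

\noindent{\sc Proof:} Follow one cell letter by letter. During a sojourn in the
$s$-cycle, the second rule has the net effect of $s$, of $s^{-1}$, or of
nothing. The tape changes only on the $\kappa$-cycle, and these changes commute
with the action of $\kappa$ on $z$. List the net letters of all sojourns up to
time $t$, including the incomplete first and last ones, and call this list the
{\em cell word}. Then $z$ evolves by applying the cell word and adding the
current tape at each of its $b$-letters.

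The cell word consists of a finite initial piece, the records of the complete
excursions, and a final piece that almost surely has length $o(t)$. Measured
by the time the cell spends at $o$, the records arrive in a Poisson process of
intensity $\lambda'$. This time is $t/|Q|+o(t)$. We shall not need any
independence between cells.

(a) The $z$-component of a vector of $R(w_t)$ lies, for each cell, in the space
$R$ of its cell word. The other components have total dimension $d_0$. Summing
over the cells gives the first inequality.

For the second, let $g_j$ be the part of $w_t$ up to its $j$th $b$-letter. Then
$w_t^{-1}R(w_t)\subseteq\sum_jg_j^{-1}S$. Since $b$ fixes $S$ and the other
letters preserve $V$, we have $g_{j+1}^{-1}S=g_j^{-1}\pi(v_j)^{-1}S$. Adding
this subspace to the earlier ones raises the dimension by at most
$\|\pi(v_j)\|$.

(b) The action of $w_t$ on $M$ is determined by its permutation of $Q$, the
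actions of the cell words on $M'$, and the images of $d_0$ basis vectors of $V$
and the tapes. Each of these images, and each vector of $R(w_t)$, is specified
by $d_0$ bits and, for each cell, a vector in the space $R$ of the cell word.

So it suffices to specify, for each cell, the action of its word and $d+d_0$
such vectors. Let $E'_t$ be sets as in the definition of
$e_{d+d_0}(M',\lambda')$, and let $\eta>0$. For large $t$, the contribution of
the complete excursions lies in $E'_{(1+\eta)t/|Q|}$. The initial and final
pieces have length at most $\eta t$, and together with their inputs allow
$2^{O(\eta t)}$ possibilities. Multiply over the cells and let $\eta\to0$.

(c) The map from the inputs to the final contents of the cells is a composition
of three linear maps. We bound the dimension of each kernel.

The first map sends the inputs to the vectors written. Since $O$ vanishes on
$U$, the $(j+1)$st write depends only on the first $j$ inputs, and on the $j$th
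through $O\pi(v_j)|_U$. By triangularity the kernel has dimension at most
$mB(\lambda)\,\loss(\C,\lambda)\,t+o(t)$.

The second map sends the writes to the final tapes and the tapes at all
$b$-letters of the cell words. The third sends these tapes to the final
contents of the cells. Its kernel has dimension $\delta(M',\lambda')t+o(t)$.

To treat the second map, call a write {\em spoiled} if the same site of the
same tape, followed through its shifts, is written again before the cell next
completes a traversal of the $b$-cycle. Two successive observations of a tape
reveal the sum of the intervening writes at each site. So the kernel has
dimension at most $m$ times the number of spoiled writes.

Writes in steps of length at least two form a proportion less than $\ee$, and
we count them all as spoiled. After any other write, follow the position of the
cell in the cover of $Q$ that unwraps the $b$-cycle, together with the
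accumulated shift of its tape. This is a symmetric chain started at
$x=(\kappa o,0)$. Kill it when a step ends at or beyond one of the two
neighbouring lifts of $o$. By then a traversal has been completed. Let $G$ be
the Green function of the killed chain.

For each $b$-letter in each word, exactly one starting state causes that letter
to be read at $x$. The probability of being spoiled is therefore at most
$B(\lambda)\max_yG(x,y)\le B(\lambda)G(x,x)$. Since $G(x,x)$ is an effective
resistance, it can only increase if we delete all steps of length at least two.
After this deletion, the time $\zeta$ spent at $\kappa o$ before killing
satisfies $\E\zeta\le1/\lambda(\kappa)+\ell(b)/\lambda(b)$. During this time the
shift performs an independent walk on $(\Z/K\Z)^3$. With
$a=\min_i\lambda(c_i)$, its return probability at time $u$ is at most
$C(1+au)^{-3/2}+CK^{-3}$. Hence
$$G(x,x)\le C/a+CK^{-3}\,\E\zeta .$$
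Finally $B(\lambda)<\ee a$ and $B(\lambda)\le4\lambda(b)$. Adding the three
bounds, and using Fatou's lemma for the spoiled writes, gives (c). \Cox

We shall also use the {\em terminal module}
$M^*=\bigoplus_{\Z^3}\FF_2^m$. Here the $c_i$ act by shifts, the other letters
act trivially, and the input space is the summand at $0$. The estimate for
spoiled writes, on $\Z^3$ and without killing, shows that
\begin{equation}\label{term}
\delta(M^*,\lambda)\le C\ee\,mB(\lambda)\qquad
\mbox{if $\lambda$ is $\ee$-good.}
\end{equation}

\subsection*{Proof of Theorem~\ref{main}}

{\em The first channel.} The free group in the hypothesis has rank at least
two. By passing to a subgroup of finite index we may assume that its rank is at
least nine. Some basis of its group of homomorphisms to $\Z$ has two members
with different ratios $\sigma_\nu/\sigma_\mu$. Otherwise, for a basis $(\chi_i)$,
all the $\chi_i$ and $\chi_i+\chi_j$ would have the same ratio, and the forms
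would be proportional. Every such basis is dual to a free basis. Killing
surplus generators, we obtain a surjection from $\Gamma_0$ to the free group on
$\A\cup\{b'\}$ for which $\chi_\alpha$ and $\chi_\beta$ have different ratios.
Regard the images of $\mu_{\Gamma_0}$ and $\nu_{\Gamma_0}$ as measures on
nonempty reduced words.

Let $\C_0$ be the following channel of width $m_0=1$. The space $V$ is
$\FF_2^2$, the subspace $U=S$ is the first axis, and $O$ is the second
coordinate. The letter $\kappa$ exchanges the coordinates, and the other
letters act trivially. For a letter measure with $r(\kappa)=r(b)$ the loss is
$2/3$.

Fix a small absolute constant $\ee_0>0$. Apply Lemma~\ref{slow} to the two
measures on nine letters, with a common bouquet. Replace $b'$ by $b$ in the
records, and call the resulting word measures $\mu_0,\nu_0$. For suitable $l(s)$
and large $n$, we have $\loss(\C_0,\nu_0)<3/4$, and the following holds with
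$k=0$:
\begin{equation}\label{indA}
\nu_k\mbox{ is $\ee_k$-good},\qquad
\frac{\sigma_\alpha(\nu_k)}{\sigma_\alpha(\mu_k)}\ne
\frac{\sigma_\beta(\nu_k)}{\sigma_\beta(\mu_k)} .
\end{equation}
Write $I=B(\nu_0)$.

{\em The later channels.} For $k\ge1$ we construct channels $\C_k$ of width
$m_k$, word measures $\mu_k,\nu_k$, and $\ee_k<1/2$, satisfying (\ref{indA}) and
\begin{equation}\label{indB}
\begin{gathered}
\leak(\C_k,\mu_k)<\ee_k,\qquad \loss(\C_k,\nu_k)<\ee_k,\qquad |\mu_k|<1/k,\\
\ee_km_k\bigl(B(\mu_k)+B(\nu_k)\bigr)<2^{-k}\ee_0I .
\end{gathered}
\end{equation}
Given stage $k\ge0$, put $J=m_k(\sigma_b(\mu_k)+\sigma_b(\nu_k))/\ee_k$, and
choose $\ee_{k+1}<1/2$ with $\ee_{k+1}J<2^{-k-1}\ee_0I$. Apply
Proposition~\ref{chan} with $\ee_{k+1}$ and
$\theta(s)=\sigma_s(\nu_k)/\sigma_s(\mu_k)$. It gives a channel $\C$ of some
width $m$ and a letter measure $r$. After a small perturbation and a rescaling
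of $r$, the numbers $l(s)=\sigma_s(\mu_k)/(2r(s))$ are positive integers.

Let $K$ be a large multiple of $m$, put $n=\lfloor\ee_kK^3/l(b)\rfloor$, and let
$Q_k$ be the bouquet with $\ell(s)=n\,l(s)$. Set $\mu_{k+1}=\mu_k^{Q_k}$ and
$\nu_{k+1}=\nu_k^{Q_k}$. Let $\C_{k+1}$ be a direct sum of copies of $\C$, of
total width $m_{k+1}=m_kK^3$. As $K\to\infty$, Lemma~\ref{slow} gives
$$n\mu_{k+1}\to r,\qquad n\nu_{k+1}\to\theta r,\qquad
m_{k+1}\bigl(B(\mu_{k+1})+B(\nu_{k+1})\bigr)\to J .$$
The essential point is that $J$ was fixed before $\C$ was chosen. For large $K$,
conditions (\ref{indA}) and (\ref{indB}) hold at stage $k+1$, and also
\begin{equation}\label{indC}
\bigl(\ell(b)+\nu_k(b)/\nu_k(\kappa)\bigr)/K^3<2\ee_k .
\end{equation}

Let $M_k$ be obtained from $\C_k$, $Q_k$ and $M_{k+1}$ by (\ref{rec}). More
precisely, substitute (\ref{rec}) into itself indefinitely, and take the direct
sum of all the copies of channel spaces and tapes that appear. The three rules
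and their inverses define the action on a summand by induction on its depth.
Each letter increases depth by at most one.

Let $\Gamma_1\le\Gamma_0$ be the stabilizer of $o$ in the bouquet on nine
letters. Recording traversals is a homomorphism from $\Gamma_1$ to the free
group on these letters. Let the letters of $\A$ act linearly on $M_0$, and let
$b'$ act by $z\mapsto bz+u$, where $u$ is the nonzero input vector. This defines
an affine action of $\Gamma_1$, with kernel $N$ say. For either walk, run in
continuous time, the affine map at time $t$ has linear part $w_t$ and
translation part in $R(w_t)$.

{\em The group $\Gamma_1/N$ is Liouville for $\mu_{\Gamma_1}$.} By
Lemma~\ref{step}(a) and (\ref{indB}),
$$\rho(M_k,\mu_k)\le\rho(M_j,\mu_j)\le2^{-j}\ee_0I\qquad(j>k),$$
so $\rho(M_k,\mu_k)=0$ for every $k$. Lemma~\ref{step}(b) and (\ref{list}) now
give, for suitable integers $d_k$,
$$e_1(M_0,\mu_0)\le e_{d_k}(M_k,\mu_k)\le4|\mu_k|\longrightarrow0 .$$
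For every $a>0$, the position after $n$ steps therefore lies in a fixed set of
size $2^{an}$ with probability tending to one. Its word length divided by $n$ is
uniformly integrable, so its entropy is $o(n)$.

{\em It is not Liouville for $\nu_{\Gamma_1}$.} Let $M_0^{(j)}$ be built like
$M_0$, but with $M_j$ replaced by the terminal module of the same input
dimension. Iterate Lemma~\ref{step}(c), using
(\ref{term})--(\ref{indC}). For an absolute constant $C$ and small enough
$\ee_0$, we get
$$\rho(M_0^{(j)},\nu_0)\ge I-(3/4+C\ee_0)I-C\sum_{k\ge1}2^{-k}\ee_0I\ge I/8 .$$
By (\ref{rho}), $\E\dim R(w_t)\ge It/8$ in $M_0^{(j)}$ for all $t$ and $j$. A
fixed word reaches only bounded depth, and $\dim R(w_t)\le|w_t|$. So the same
inequality holds in $M_0$, by dominated convergence, and $\rho(M_0,\nu_0)\ge I/8$.

Condition on all the records, except for the choice between $b$ and $b'$ in
records of length one. These choices are independent bits with a fixed
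nondegenerate law. The translation part is an affine function of them. Its rank
is at least $\dim R(w_t)$ minus the number of $b$-letters in longer records,
hence at least $(1/8-\ee_0)It-o(t)$. The entropy of an affine function of such
bits is at least its rank times the entropy of one bit. Thus the entropy of the
walk grows linearly.

{\em Passing to $\Gamma$.} Call a subgroup of $\Gamma$ {\em $\mu$-ergodic} if
every bounded $\mu$-harmonic function invariant under right translation by it
is constant. This property is preserved by conjugation. For a normal subgroup
of a subgroup of finite index, it is equivalent to zero entropy of the induced
walk on the quotient. We have shown that $N$ is $\mu$-ergodic and not
$\nu$-ergodic.

Let $\Gamma_2$ be the normal core of $\Gamma_1$ in $\Gamma$. Then
$N\cap\Gamma_2$ is normal in $\Gamma_1$ and has finite index in $N$, so it is
$\mu$-ergodic. It has finitely many conjugates in $\Gamma$, all normal in
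$\Gamma_2$. Their intersection $N'$ is $\mu$-ergodic by subadditivity of entropy.
It is not $\nu$-ergodic, since $N'\le N$. Hence $\Gamma/N'$ is the required
quotient. \Cox

\section{Corollaries and examples}

Subgroups of a free group are free, so Theorem~\ref{main} and Wald's identity
give the following.

\begin{cor}\label{cov}
Let $\mu,\nu$ be step distributions on a free group of rank at least $2$. If
every $\mu$-Liouville quotient is $\nu$-Liouville, then there is one constant
$a>0$ such that $\sigma_\nu=a\sigma_\mu$ on every subgroup of finite index.
\end{cor}

In the other direction we use Theorem~2.2 of Benjamini, Pemantle and Peres
(1995). For a transient chain started at $o$, the probability of visiting a set
lies between one half of its capacity and its capacity, in the Martin kernel
$G(x,y)/G(o,y)$. The same holds for infinitely many visits and the asymptotic
capacity. This gives (ii)$\,\Rightarrow\,$(iii) in Theorem~\ref{free}, and
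(iii)$\,\Rightarrow\,$(ii) follows by considering single points. The next
statement, essentially contained in their Section~3, gives
(ii)$\,\Rightarrow\,$(i).

\begin{pr}\label{easy}
Two transient walks on a group whose Green functions are comparable have the
same Liouville quotients.
\end{pr}

\noindent{\sc Proof:} Let $h$ be a nonconstant bounded $\nu$-harmonic function
lifted from $\Gamma/N$, and put $\Lambda=\{h>(\inf h+\sup h)/2\}$. Let
$u_\mu(x)$ and $u_\nu(x)$ be the probabilities of visiting $\Lambda$ infinitely
often from $x$. Optional stopping gives $\inf u_\nu=0$ and $\sup u_\nu=1$. By the
capacity estimate, $u_\mu$ is comparable to $u_\nu$ uniformly in $x$. So $u_\mu$
is a nonconstant bounded $\mu$-harmonic function on $\Gamma/N$. \Cox

\noindent{\bf Example 1:} {\em Nearest-neighbour walks.} If $\mu$ is supported
on the free generators and their inverses, then $\sigma_\mu(\chi_s)=2\mu(s)$.
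Within this class, the Liouville quotients determine $\mu$ itself.

\medskip
\noindent{\bf Example 2:} {\em A time change.} If $\nu=(\mu+\mu*\mu)/2$, then
$G_\nu=\sum_ja_j\mu^{*j}$, where $a_j\in[1/2,1]$ is the renewal sequence for
steps $1$ and $2$. So $\mu$ and $\nu$ have the same Liouville quotients, and
condition (ii) cannot be replaced by $\mu=\nu$.

\section{Random walks on trees}

\noindent{\sc Proof of Theorem~\ref{free}:} It remains to deduce (ii) from the
conclusion of Corollary~\ref{cov}. We shall recover the Green function, up to
constant factors, from the covariance forms.

Let $x,y$ be distant vertices of the Cayley tree. Choose an edge at $x$ that
points away from $y$, and let $A$ be the half-tree beyond it. Choose a half-tree
$A'$ at $y$ in the same way. Write $\Delta=I-P$, where $P$ is the transition
operator of $\mu$, and $G=G_\mu$. The functions $\Delta{\bf1}_A$ and
$\Delta{\bf1}_{A'}$ are finitely supported and have sum zero. Put
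$$J_\mu(x,y)=\langle\Delta{\bf1}_A,\,G\Delta{\bf1}_{A'}\rangle .$$

Embed $F$ with finite index in $SL_2(\Z)$. By Selberg's theorem its reductions
modulo large primes are expanders, and their girths tend to infinity (see
Lubotzky 1994). In such a quotient $F/F_0$, counting signed crossings of the
images of our two edges defines homomorphisms $\chi,\chi'$ on $F_0$.

The minimum in (\ref{dir}) equals
$\sum\mu(w)\omega(w,q)^2-2\langle\psi,\Delta^{-1}\psi\rangle$, where
$\psi(q)=-\sum_w\mu(w)\omega(w,q)$. For our two edges the functions $\psi,\psi'$
are the projections of $\Delta{\bf1}_A$ and $\Delta{\bf1}_{A'}$. If the girth is
large, no step crosses both edges. So the bilinear form associated with
$\sigma_\mu$ takes the value
$$-2\int_0^\infty\langle\psi,e^{-t\Delta}\psi'\rangle\,dt$$
at $(\chi,\chi')$. The spectral gap makes these integrals converge uniformly, so
they tend to $-2J_\mu(x,y)$ as the girth grows. Corollary~\ref{cov} therefore
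gives $J_\nu=aJ_\mu$.

We claim that $J_\mu(x,y)\asymp G(x,y)$, with constants depending only on $\mu$.
Let $h_A(z)$ be the probability that the walk from $z$ eventually stays in $A$.
Then $G\Delta{\bf1}_A={\bf1}_A-h_A$, and similarly for $A'$. Hence
$J_\mu(x,y)=-\langle\Delta{\bf1}_A,h_{A'}\rangle$.

Let $K$ be a ball of fixed radius about $x$ that contains both ends of every
step entering or leaving $A$. For $u\in K$, let $q(u)$ be the probability that
the walk from $u$ never returns to $K$ and eventually stays in $A'$. Then $q=0$
on $A\cap K$. The last exit decomposition gives
$h_{A'}(z)=\sum_{u\in K}G(z,u)q(u)$ for $z\in K$. Since $\Delta{\bf1}_A$ is
supported in $K$ and $G$ is symmetric,
$$J_\mu(x,y)=\sum_{u\in K}q(u)h_A(u)\asymp\sum_{u\in K}q(u)\asymp h_{A'}(x).$$
To enter $A'$, the walk must come within a bounded distance of $y$, and from
there it hits $y$ with probability bounded below. From $y$ it eventually stays
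in $A'$ with probability bounded below. So $h_{A'}(x)\asymp G(x,y)$, proving the
claim.

The claim applies to $\nu$ as well. Thus $G_\mu(x,y)\asymp G_\nu(x,y)$ for
distant $x,y$, and hence for all $x,y$. \Cox

\section{Brownian motion and Riemann surfaces}

We use the discretization of Lyons and Sullivan (1984), in the form developed by
Kaimanovich (1992), Ballmann and Ledrappier (1996), Karlsson and Ledrappier
(2007), and Ballmann and Polymerakis (2021, 2022). For a closed Riemannian
manifold $X$, it provides a symmetric probability measure $\mu$ on
$\Gamma=\pi_1(X)$, with full support and an exponential moment, that has two
properties.
\begin{itemize}
\item Restriction to an orbit is an equivariant bijection from the bounded
harmonic functions on the universal cover to the bounded $\mu$-harmonic
functions.
\item There are randomized stopping times $T_j$, with $T_j/j$ tending to a
positive constant, at which Brownian motion is within a bounded distance of a
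$\mu$-walk on this orbit.
\end{itemize}
By the first property, the cover with deck group $\Gamma/N$ is Liouville exactly
when $\Gamma/N$ is $\mu$-Liouville.

Let $Y$ be a finite cover of $X$ with fundamental group $\Gamma_0$. The
{\em Hodge norm} of $\chi\in H^1(Y,\R)$ is the $L^2$ norm of its harmonic
representative. The integral of this representative along Brownian motion is a
martingale, with quadratic variation asymptotic to $t\|\chi\|^2/{\rm vol}(Y)$.
At the times $T_j$ for which the walk is in $\Gamma_0$, it differs by a bounded
amount from the value of $\chi$ on the walk. Comparing the two central limit
theorems shows that $\sigma_\mu(\chi)$ is a constant multiple of $\|\chi\|^2$.
Theorem~\ref{main} therefore gives the following, in any dimension.

\begin{cor}\label{man}
Consider two Riemannian metrics on a closed manifold. Suppose that the
fundamental group of a finite cover maps onto a free group, and that the two
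Hodge norms are not proportional on the classes pulled back from this free group.
Then some regular cover of the manifold is Liouville for the first metric and not
for the second.
\end{cor}

\noindent{\sc Proof of Theorem~\ref{surf}:} Orient the surfaces so that $f$
preserves orientation. Let $\Gamma_0$ be a normal subgroup of finite index in
$\Gamma=\pi_1(X)$, and let $\tilde f:Y\to Y'$ be a lift of $f$ to the
corresponding covers. Use $\tilde f$ to identify their cohomology.

A primitive sublattice of rank two in $H^1(Y,\Z)$ on which the cup product
vanishes is pulled back from a free quotient of $\Gamma_0$. Indeed, a basis of it
extends to a symplectic basis, and every symplectic basis is dual to a standard
system of generators (Farb and Margalit 2012, Chapter~6). By
Corollary~\ref{man}, the ratio of the two Hodge norms is constant on each such
sublattice.

Since the genus is at least two, any two integral classes are both orthogonal,
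for the cup product, to some nonzero integral class. So the two norms are
proportional on all of $H^1(Y,\R)$. Their Gram matrices in a symplectic basis both
have determinant one, so the norms are equal. The norm and the cup product
determine the Hodge star. Thus $\tilde f$ induces an isomorphism of polarized
Jacobians.

By the precise form of Torelli's theorem (Milne 1986, Theorem~12.1), there is a
conformal isomorphism $\tilde\varphi:Y\to Y'$ that induces $\pm\tilde f_*$ on
first homology. For a deck transformation $g$, the maps
$\tilde\varphi g\tilde\varphi^{-1}$ and $\tilde fg\tilde f^{-1}$ are conformal
automorphisms of $Y'$ with the same action on homology, so they are equal.
Therefore $\tilde\varphi$ descends to an isometry $\varphi:X\to X'$, and
$\tilde f^{-1}\tilde\varphi$ commutes with the deck group. In other words,
$f^{-1}\varphi$ preserves $\Gamma_0$ and induces an inner automorphism of
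$\Gamma/\Gamma_0$.

Let $\Gamma_0$ run through a decreasing sequence that is cofinal among the
subgroups of finite index. There are only finitely many isometries $X\to X'$, so
one of them, $\varphi$, occurs infinitely often. Each element of $\Gamma$ is then
conjugate to its image under $f^{-1}\varphi$ in every finite quotient. Surface
groups are conjugacy separable (Stebe 1972), so the two elements are conjugate in
$\Gamma$. An automorphism of a surface group that preserves all conjugacy classes
is inner (Grossman 1974). Hence $f$ is homotopic to $\varphi$. \Cox

\section{Concluding remarks}

\noindent{\bf 1.} Several ingredients have precedents. A set in a tree that is
typical for one walk and rare for another is the basis of the example of
Benjamini (1991). Benjamini and Revelle (2011) found incomparable Green functions
on Liouville groups. Bounding entropy by repeatedly passing to induced walks is
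the method of Bartholdi and Vir\'ag (2005) and Kaimanovich (2005). Finite pieces
driven at widely separated scales appear in Brieussel and Zheng (2021), and
entropy is compared with the dimension of a span in Erschler and Frisch (2022).
The passage from a routing to generic matrices in (\ref{rank}) is the principle
of algebraic network coding (Koetter and M\'edard 2003). The formula for $J_\mu$
in Section~4 is a discrete form of Doob's (1962) expression for Dirichlet
integrals in terms of the Na\"\i m kernel.

\medskip
\noindent{\bf 2.} The difficulty in Proposition~\ref{chan} is that a finite
system is recurrent, so both walks eventually visit every set. The height
coordinate overcomes this. Kicks spread over many tokens add up to order
$\sqrt T$, whereas kicks collected on the single sign $\xi(*)$ add up to order
$T/L$. Only one of the two walks offers enough opportunities to collect them.

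\medskip
\noindent{\bf 3.} The quotient in Theorem~\ref{main} depends on both measures,
and the construction gives no finite presentation of it. In particular, we do not
decide whether the Liouville property of the {\em universal} cover of a closed
manifold can depend on the metric.

\medskip
\noindent{\bf 4.} We do not know whether Theorem~\ref{free} extends to all
nonelementary hyperbolic groups. Our proof needs many free quotients of subgroups
of finite index.

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Ballmann, W. and Ledrappier, F. (1996). Discretization of positive harmonic
functions on Riemannian manifolds and Martin boundary. {\em S\'emin. Congr.}
{\bf 1}.
\item Ballmann, W. and Polymerakis, P. (2021). Equivariant discretizations of
diffusions, random walks, and harmonic functions. {\em Enseign. Math.} {\bf 67}.
\item Ballmann, W. and Polymerakis, P. (2022). Equivariant discretizations of
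diffusions and harmonic functions of bounded growth. {\em Israel J. Math.}
{\bf 247}.
\item Bartholdi, L. and Vir\'ag, B. (2005). Amenability via random walks.
{\em Duke Math. J.} {\bf 130}.
\item Benjamini, I. (1991). Instability of the Liouville property for
quasi-isometric graphs and manifolds of polynomial volume growth.
{\em J. Theoret. Probab.} {\bf 4}.
\item Benjamini, I., Pemantle, R. and Peres, Y. (1995). Martin capacity for
Markov chains. {\em Ann. Probab.} {\bf 23}.
\item Benjamini, I. and Revelle, D. (2011). Instability of set recurrence and
Green's function on groups with the Liouville property. {\em Potential Anal.}
{\bf 34}.
\item Brieussel, J. and Zheng, T. (2021). Speed of random walks, isoperimetry and
compression of finitely generated groups. {\em Ann. of Math.} {\bf 193}.
\item Derriennic, Y. (1980). Quelques applications du th\'eor\`eme ergodique
sous-additif. {\em Ast\'erisque} {\bf 74}.
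\item Doob, J. L. (1962). Boundary properties of functions with finite Dirichlet
integrals. {\em Ann. Inst. Fourier} {\bf 12}.
\item Dynkin, E. B. and Malyutov, M. B. (1961). Random walks on groups with a
finite number of generators. {\em Dokl. Akad. Nauk SSSR} {\bf 137}.
\item Erschler, A. and Frisch, J. (2022). Poisson boundary of group extensions.
Preprint.
\item Farb, B. and Margalit, D. (2012). {\em A Primer on Mapping Class Groups.}
Princeton.
\item Forghani, B. and Frisch, J. (2026). Non-stability of Liouville measures
under convex combinations. arXiv:2602.01318.
\item Furstenberg, H. (1971). Random walks and discrete subgroups of Lie groups.
{\em Advances in Probability and Related Topics} {\bf 1}.
\item Gournay, A. (2026). Harmonic projections, recurrent extensions and
stability of the Liouville property. arXiv:2602.00187.
\item Grossman, E. K. (1974). On the residual finiteness of certain mapping class
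groups. {\em J. London Math. Soc.} {\bf 9}.
\item Kaimanovich, V. A. (1992). Discretization of bounded harmonic functions on
Riemannian manifolds and entropy. In {\em Potential Theory (Nagoya, 1990)}.
\item Kaimanovich, V. A. (2005). ``M\"unchhausen trick'' and amenability of
self-similar groups. {\em Internat. J. Algebra Comput.} {\bf 15}.
\item Kaimanovich, V. A. and Vershik, A. M. (1983). Random walks on discrete
groups: boundary and entropy. {\em Ann. Probab.} {\bf 11}.
\item Karlsson, A. and Ledrappier, F. (2007). Propri\'et\'e de Liouville et
vitesse de fuite du mouvement brownien. {\em C. R. Math. Acad. Sci. Paris}
{\bf 344}.
\item Koetter, R. and M\'edard, M. (2003). An algebraic approach to network
coding. {\em IEEE/ACM Trans. Networking} {\bf 11}.
\item Lubotzky, A. (1994). {\em Discrete Groups, Expanding Graphs and Invariant
Measures.} Birkh\"auser.
\item Lyons, T. (1987). Instability of the Liouville property for quasi-isometric
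Riemannian manifolds and reversible Markov chains. {\em J. Differential Geom.}
{\bf 26}.
\item Lyons, T. and Sullivan, D. (1984). Function theory, random paths and
covering spaces. {\em J. Differential Geom.} {\bf 19}.
\item Milne, J. S. (1986). Jacobian varieties. In {\em Arithmetic Geometry.}
Springer.
\item Peres, Y. and Zheng, T. (2020). On groups, slow heat kernel decay yields
Liouville property and sharp entropy bounds. {\em Int. Math. Res. Not.};
arXiv:1609.05174.
\item Stebe, P. F. (1972). Conjugacy separability of certain Fuchsian groups.
{\em Trans. Amer. Math. Soc.} {\bf 163}.
\end{list}

\end{document}
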